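\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ent}{Ent}

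\begin{document}

\title[Square-free values on $\SL_n$ and on quadrics]
{Square-free values of polynomials\\ on $\SL_n$ and on quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-singular form of degree $d\ge 3$ takes square-free values
with the expected density on $\SL_n(\ZZ)$, and on the integral points of an
indefinite affine quadric in $n$ variables, as soon as $n\ge d^{C\log d}$ for an
absolute constant $C$. For quadrics the error term saves a power. Large square
divisors are excluded by an entropy inequality for random polynomials, which on
$\SL_n(\ZZ)$ is applied along bounded pieces of unipotent orbits.
\end{abstract}

\subjclass[2020]{11N32 (11D09, 11D45, 20G30, 37A17)}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

An integer is \emph{$r$-free} if no $r$th power of a prime divides it. The
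density of $r$-free values of a polynomial is easy to predict. To confirm the
prediction one must show that few values are divisible by $p^r$ for primes $p$
far beyond the range of equidistribution, and this is hardest when $r=2$. We do
so here for forms of arbitrarily large degree on two families of symmetric
varieties.

Let $Y$ be an affine variety defined over $\ZZ$ and let $f$ be a polynomial with
integer coefficients. Browning and Gorodnik \cite{BG} introduced the
\emph{permeation number} $r^\square(Y,f)$. It is the smallest $r\ge2$ for which
the points $\x\in Y(\ZZ)$ with $f(\x)$ $r$-free are Zariski dense. Following
them, we say that $f$ has an \emph{$r$-power divisor on $Y$} when, for some prime
$p$, all its values on $Y(\ZZ_p)$ are multiples of $p^r$. They proved that
$r^\square(Y,f)$ is finite for generic $f$ on a wide class of symmetric
varieties, and they counted the $r$-free values for large $r$. For a non-singular
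form of degree $d\ge2$ on a quadric in $n\ge4$ variables they require
\[
r\ge dn^2/(n-1).
\]
They reach $r=2$ for linear $f$, as Baker \cite{baker} had done for the
coordinate functions.

Square-free values are poorly understood even on affine space. In one variable,
Hooley \cite{hooley} treated cubics, and Browning \cite{browning} treated
$r$-free values for $r\ge(3d+1)/4$. Quartics, and $r=d-2$ in general, were
settled only recently \cite{openai}. Greaves \cite{greaves} handled binary forms
of degree at most $6$. Granville \cite{granville} and Poonen \cite{poonen} allow
any degree but assume the $abc$-conjecture. In many variables Destagnol and Sofos
\cite{DS} apply the circle method of Birch \cite{birch}, and a quadric constraint
is within the scope of its extension by Browning and Heath-Brown \cite{BHB}.
These methods need a number of variables that is exponential in $d$, as does the
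recent refinement of Diao and Wurzinger \cite{DW}. They do not cover $\SL_n$,
which has degree $n$ and only $n^2$ variables. There the affine sieve of Nevo and
Sarnak \cite{NS} produces almost prime values, and so $r$-free values for large
$r$.

Our first result concerns $Y=\SL_n$. Let $\|\cdot\|$ be the Euclidean norm on
matrices, let $\Gamma=\SL_n(\ZZ)$ and put
$\Gamma_H=\{\gamma\in\Gamma:\|\gamma\|\le H\}$. For any $Y$ and $f$ we write
\[
\varrho(\ell)=\#\{\x\in Y(\ZZ/\ell\ZZ):f(\x)\equiv0\pmod \ell\}.
\]

\begin{theorem}\label{t:SL}
Let $d\ge2$ and $n\ge(d+1)^{4\log_2d+13}$. Let $f$ be a non-singular form of
degree $d$ in $n^2$ variables, with integer coefficients. Then for every $r\ge2$,
\[
\lim_{H\to\infty}
\frac{\#\{\gamma\in\Gamma_H:\text{$f(\gamma)$ is $r$-free}\}}{\#\Gamma_H}
=\prod_p\left(1-\frac{\varrho(p^r)}{\#\SL_n(\ZZ/p^r\ZZ)}\right).
\]
The product is positive unless $f$ has an $r$-power divisor on $\SL_n$.
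\end{theorem}

Next, let $Q\in\ZZ[X_1,\dots,X_n]$ be a non-singular indefinite quadratic form,
of any signature, and let $m\neq0$ be an integer that it represents. Let $Y$ be
the quadric
\begin{equation}\label{eq:quadric}
Q(X_1,\dots,X_n)=m.
\end{equation}
Write $|\x|=\max|x_i|$, and let $N_r(Y,f;H)$ be the number of $\x\in Y(\ZZ)$ with
$|\x|\le H$ for which $f(\x)$ is $r$-free. The relevant densities are
\begin{align*}
\mu_\infty(Y;H)&=\lim_{\epsilon\to0}\epsilon^{-1}
\operatorname{vol}\{|\x|\le H:|Q(\x)-m|<\epsilon/2\}\asymp H^{n-2},\\
\mathfrak S(Y,f,r)&=\prod_p\lim_{t\to\infty}p^{-t(n-1)}
\#\{\x\in Y(\ZZ/p^t\ZZ):p^r\nmid f(\x)\}.
\end{align*}

\begin{theorem}\label{t:quadric}
Let $d\ge3$ and $n\ge d^{4\log_2d+4}$. Let $Y$ be the quadric
\eqref{eq:quadric} and let $f\in\ZZ[X_1,\dots,X_n]$ be a non-singular form of
degree $d$. Then for every $r\ge2$ there is $\delta>0$ such that
\[
N_r(Y,f;H)=\mathfrak S(Y,f,r)\mu_\infty(Y;H)+O(H^{n-2-\delta}).
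\]
The product $\mathfrak S(Y,f,r)$ is positive unless $f$ has an $r$-power divisor
on $Y$.
\end{theorem}

In both settings the permeation number is therefore as small as congruences
allow.

\begin{corollary}\label{c:perm}
Under the hypotheses of Theorem \ref{t:SL} or \ref{t:quadric}, $r^\square(Y,f)$
is the least $r\ge2$ for which $f$ has no $r$-power divisor on $Y$. In particular
$r^\square(Y,f)=2$ if there is no $2$-power divisor.
\end{corollary}

The proofs rest on the fact that $f$ takes many distinct values on $Y(\ZZ)$. The
exponent $d-1/5$ in the following result could not be replaced by anything larger
than $d$.

\begin{theorem}\label{t:values}
Assume the hypotheses of Theorem \ref{t:SL} or \ref{t:quadric}. For each $H$ let
$\cS_H$ be a set of at most $H^{d-1/5}$ integers. Then, among the points
$\x\in Y(\ZZ)$ of norm at most $H$, the proportion with $f(\x)\in\cS_H$ tends to
$0$.
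\end{theorem}

We do not treat all symmetric varieties, nor forms of large degree in a fixed
dimension. Some hypothesis on $f$ is unavoidable at present, since $f$ could
otherwise be an arbitrary polynomial in a single coordinate. Our lower bounds for
$n$ have not been optimised, and they fall below $2^d$ only when $d$ is a few
hundred. Implied constants may depend on $Y$, $f$, $r$ and on small parameters
such as $\ve$ and $\eta$. When a subscript is shown, it lists the full
dependence.

We now describe the argument. Consider a random polynomial $P(t_1,\dots,t_M)$ of
degree $d$. Suppose that its coefficients of top degree behave like independent
variables of entropy $h$, and assume nothing about the others. We show in
\S\ref{s:values} that the values of $P$ on a small grid have entropy at least
$(1-d2^{-M})h$ on average. Thus $O(\log d)$ auxiliary directions suffice, and
they involve only $d^{O(\log d)}$ coefficients. This takes the place of the $2^d$
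shifts in Weyl differencing.

On $\SL_n(\ZZ)$ we take $P(\bt)=f(\gamma u(\bt))$, where $u(\bt)$ runs over an
abelian unipotent group. The top coefficients then depend on only a few columns
of $\gamma$. These columns vary freely in a box, so the equation $\det\gamma=1$
disappears. The difficulty is that $\Gamma_H$ is far from invariant under
$u(\bt)$. In \S\ref{s:SL} we use ergodic theory to move any dense subset of
$\Gamma_H$ into a lopsided ball that is nearly invariant, at a cost in density
that does not depend on how lopsided the ball is. On quadrics we instead fibre
$Y$ into conics, in \S\ref{s:quadrics}. The small moduli are dealt with in
\S\ref{s:small} using \cite{BG} and \cite{NS}.

The averaging step in our entropy inequality is that of Han \cite{han}. The gain
of a factor $2$ for each new direction resembles Bourgain's treatment of
Besicovitch $(n,k)$-sets \cite{bourgain}. The idea of finding nearly invariant
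sets inside the balls of a non-amenable group through its boundary appears in
work of Bowen and Nevo \cite{BN}.

\section{Counting the values of a polynomial map}\label{s:values}

\subsection{The main estimate}
Let $\F=(F_1,\dots,F_R)$ be a system of forms in $N$ variables with integer
coefficients, where $F_i$ has degree $d_i$ and $1\le d_i\le d$. Let $M\ge1$.
Given vectors $\bv_l,\bv_l'\in\ZZ^N$ for $1\le l\le M$, we expand
\begin{equation}\label{eq:regular}
\nabla F_i\Big(\sum_{l=1}^Mt_l(\bv_l+s\bv_l')\Big)
=\sum_{|\beta|=d_i-1}\ \sum_{j=0}^{d_i-1}\bt^\beta s^j\,\mathbf c_{i,\beta,j}.
\end{equation}
We call $\F$ \emph{$M$-regular} if the $\bv_l,\bv_l'$ can be chosen so that the
vectors $\mathbf c_{i,\beta,j}\in\ZZ^N$, taken over all $i,\beta,j$, are linearly
independent. Every subsystem of an $M$-regular system is $M$-regular. Put
\[
D_M=\sum_{i=1}^Rd_i\big(1-(d_i-1)2^{-M}\big).
\]

\begin{theorem}\label{t:main}
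Let $\F$ be $M$-regular and let $\ve>0$. There is $\theta>0$ such that, for all
large $H$, every set $\cA\subset\ZZ^N\cap[-H,H]^N$ with $\#\cA\ge H^{N-\theta}$
satisfies
\[
\#\F(\cA)\ge H^{D_M-\ve}.
\]
\end{theorem}

All our random variables take finitely many values, and $\Ent$ denotes Shannon
entropy. The entropy of a variable is at most the logarithm of the number of its
values, and is at least $-\log\pi$ if each value has probability at most $\pi$.

\begin{corollary}\label{c:entropy}
Let $\F$ be $M$-regular. Let $\z_H\in\ZZ^N$ be random vectors with
$|\z_H|\ll H$, such that $\Pr(\z_H\in\cA_H)\to0$ whenever $\#\cA_H=o(H^N)$. Then
\[
\Ent(\F(\z_H))\ge(D_M-o(1))\log H.
\]
\end{corollary}

\begin{proof}
At most $H^{D_M-2\ve}$ values of $\F(\z_H)$ have probability at least
$H^{-D_M+2\ve}$. By Theorem \ref{t:main} they have $o(H^N)$ preimages of size
$O(H)$, so their total probability is $o(1)$. The other values contribute at
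least $(1-o(1))(D_M-2\ve)\log H$ to the entropy.
\end{proof}

\subsection{An entropy inequality}
The next result is the heart of the paper.

\begin{lemma}\label{l:entropy}
Let $M\ge0$ and $T=T_1\times\dots\times T_M$, where each $T_l$ is a set of $d+1$
integers. Let $P_1,\dots,P_R\in\ZZ[t_1,\dots,t_M]$ be random polynomials with
$\deg P_i\le e_i\le d$. Call the coefficients of the monomials of degree $e_i$ in
$P_i$ its \emph{top coefficients}, and give each of them a weight $h_i\ge0$. Let
$\Lambda\ge0$, and suppose that every collection of top coefficients has joint
entropy at least its total weight minus $\Lambda$. Then
\[
\frac1{\#T}\sum_{\bt\in T}\Ent\big(P_1(\bt),\dots,P_R(\bt)\big)
\ge\sum_{i=1}^Rh_i(1-e_i2^{-M})-\Lambda.
\]
\end{lemma}

\begin{proof}
We use induction on $M$. When $M=0$, each $P_i$ with $e_i=0$ is its own top
coefficient, and the other terms of the sum on the right are at most $0$.

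Let $M\ge1$. Write $\bt=(\tau,\bt')$ and
\[
P_i(\tau,\bt')=\sum_{b=0}^{e_i}\tau^{e_i-b}P_{i,b}(\bt'),
\qquad\deg P_{i,b}\le b.
\]
With these degree bounds, the top coefficients of $P_{i,0},\dots,P_{i,e_i}$ are
exactly those of $P_i$. Fix $\bt'$. For $0\le j\le d$, let $A_j(\tau)$ be the
list of the $P_i(\tau,\bt')$ with $e_i=j$. Let $G_j$ be the list of all the
$P_{i,b}(\bt')$ with $e_i\le j$, and let $G_{-1}$ be empty. The lists
$A_0(\tau),\dots,A_{j-1}(\tau)$ are functions of $G_{j-1}$, so the chain rule
gives
\[
\Ent\big(P_1(\bt),\dots,P_R(\bt)\big)
\ge\sum_{j=0}^d\Ent(A_j(\tau)\mid G_{j-1}).
\]
By interpolation, $G_j$ is determined by $G_{j-1}$ together with $A_j(\tau)$ for
any $j+1$ values of $\tau$. Hence the sum of $\Ent(A_j(\tau)\mid G_{j-1})$ over
any $j+1$ elements of $T_1$ is at least $\Ent(G_j)-\Ent(G_{j-1})$. Averaging over
all such subsets of $T_1$, we obtain
\[
\frac1{d+1}\sum_{\tau\in T_1}\Ent\big(P_1(\bt),\dots,P_R(\bt)\big)
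\ge\sum_{j=0}^d\frac{\Ent(G_j)-\Ent(G_{j-1})}{j+1}
=\sum_{j=0}^dw_j\Ent(G_j).
\]
Here the $w_j$ are the positive numbers with $w_e+\dots+w_d=1/(e+1)$ for
$0\le e\le d$.

By the inductive hypothesis, the average of $\Ent(G_j)$ over $\bt'$ is at least
\[
\sum_{e_i\le j}h_i\sum_{b=0}^{e_i}(1-b2^{1-M})-\Lambda
=\sum_{e_i\le j}h_i(e_i+1)(1-e_i2^{-M})-\Lambda.
\]
Multiplying by $w_j$ and summing over $j$ completes the induction.
\end{proof}

To find grids inside a dense set we use a standard argument of Erd\H os
\cite{erdos}. We write $[L]=\{1,\dots,L\}$.

\begin{lemma}\label{l:grid}
Let $A$ be a random subset of $[L]^M$ with expected density at least $\delta$.
Suppose that $L\ge MK^2\delta^{-K^M}$. Then there are sets
$T_1,\dots,T_M\subset[L]$, each with $K$ elements, such that
$\Pr(T_1\times\dots\times T_M\subset A)\ge\frac12\delta^{K^M}$.
\end{lemma}

\begin{proof}
Let each $T_l$ consist of $K$ independent uniform samples from $[L]$. We apply
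Jensen's inequality once in each coordinate and once over $A$. This shows that
$\prod T_l\subset A$ with probability at least $\delta^{K^M}$. A repetition
occurs in some $T_l$ with probability at most
$MK^2/(2L)\le\frac12\delta^{K^M}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Here the implied constants depend only on $\F$, $M$ and the vectors in
\eqref{eq:regular}. For a parameter $L\le H$, put $B=\lfloor H/L\rfloor$ and
\[
\bv(\bt)=\sum_{l=1}^Mt_l(\bv_l+B\bv_l').
\]
There is a constant $C$ such that $H+|\bv(\bt)|\le CH$ for $\bt\in[L]^M$. If $\z$
is uniform on $\ZZ^N\cap[-CH,CH]^N$, it follows that
$\Pr(\z+\bv(\bt)\in\cA)\gg H^{-\theta}$ for each such $\bt$. Apply Lemma
\ref{l:grid} with $K=d+1$ and a suitable $L\ll H^{O(\theta)}$. We obtain a grid
$T$ and a set $\mathscr Z$ of $\gg H^{N-O(\theta)}$ vectors $\z$ such that
$\z+\bv(\bt)\in\cA$ for all $\bt\in T$.

Now let $\z$ be uniform on $\mathscr Z$ and put
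\[
P_i(\bt)=F_i(\z+\bv(\bt))-F_i(\bv(\bt)).
\]
This has degree at most $e_i=d_i-1$. Its part of degree $e_i$ is
$\z\cdot\nabla F_i(\bv(\bt))$, so its top coefficients are
\[
\sum_{j=0}^{d_i-1}B^j\,(\mathbf c_{i,\beta,j}\cdot\z).
\]
Each $\mathbf c_{i,\beta,j}\cdot\z$ is $O(BL)$. Hence the value of a top
coefficient leaves $O(L^{d})$ possibilities for the $d_i$ linear forms that occur
in it. Any $W$ of these linear forms are independent, so they take prescribed
values for $O(H^{N-W})$ vectors $\z$. The hypothesis of Lemma \ref{l:entropy}
therefore holds with $h_i=d_i\log H$ and $\Lambda=O(\theta\log H+1)$.

For each $\bt\in T$ the vector $(P_i(\bt))_i$ takes at most $\#\F(\cA)$ values.
Thus $\log\#\F(\cA)\ge D_M\log H-\Lambda$, and it remains to take $\theta$ small.
\end{proof}

\subsection{A criterion for regularity}
Let $\Psi$ be a vector-valued polynomial map on a product $W_1\times W_2$ of
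complex vector spaces, bihomogeneous of bidegree $(e_1,e_2)$ with $e_1\ge1$. The
second factor may be absent. For $i=1,2$ let $\phi_{i,1},\phi_{i,2},\dots$ be
finitely many polynomials in auxiliary variables, with span $\cP_i$. Let $\cP$ be
the span of all products of $e_1$ elements of $\cP_1$ and $e_2$ elements of
$\cP_2$. For a list $\w$ of vectors $\w_{i,j}\in W_i$, the vector
\[
\Psi_\w=\Psi\Big(\sum_j\phi_{1,j}\w_{1,j},\sum_j\phi_{2,j}\w_{2,j}\Big)
\]
has its entries in $\cP$.

\begin{lemma}\label{l:generic}
Suppose that the zero set of $\Psi$ has codimension at least $\rho$. Then for
each non-zero linear functional $\lambda$ on $\cP$, the set
$\{\w:\lambda(\Psi_\w)=0\}$ has codimension at least $\rho$. If $\rho\ge\dim\cP$
and $\w$ is generic, then the coefficient vectors of $\Psi_\w$ with respect to a
basis of $\cP$ are linearly independent.
\end{lemma}

\begin{proof}
By polarisation, $\cP$ is spanned by the products $a_1^{e_1}a_2^{e_2}$ with
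$a_i\in\cP_i$. Choose non-zero $a_i=\sum_j\xi_{i,j}\phi_{i,j}$ with
$\lambda(a_1^{e_1}a_2^{e_2})\ne0$. The lists of the shape
$\w_{i,j}=\xi_{i,j}\y_i$ form a linear subspace isomorphic to $W_1\times W_2$, on
which
\[
\lambda(\Psi_\w)=\lambda(a_1^{e_1}a_2^{e_2})\Psi(\y_1,\y_2).
\]
The codimension of a cone is at least the codimension, inside a linear subspace,
of its intersection with that subspace. This proves the first claim. The second
follows because $\lambda$ varies in a projective space of dimension less than
$\rho$.
\end{proof}

\section{Small moduli and the proof of Theorems \ref{t:SL} and \ref{t:quadric}}
\label{s:small}

We shall deduce both theorems from the following estimates for large moduli,
which are proved in \S\ref{s:quadrics} and \S\ref{s:SL} respectively.

\begin{prop}\label{p:tail-quadric}
In the setting of Theorem \ref{t:quadric}, for every $\eta>0$ there is $\delta>0$
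such that
\[
\#\{\x\in Y(\ZZ):|\x|\le H,\ \text{$p^2\mid f(\x)$ for some $p>H^\eta$}\}
\ll H^{n-2-\delta}.
\]
\end{prop}

\begin{prop}\label{p:tail-SL}
In the setting of Theorem \ref{t:SL}, for every $\eta>0$ we have
\[
\#\{\gamma\in\Gamma_H:\text{$p^2\mid f(\gamma)$ for some $p>H^\eta$}\}
=o(H^{n^2-n}).
\]
\end{prop}

\subsection{Proof of Theorem \ref{t:quadric}}
We quote three facts from \cite{BG}. By \cite[Lemma~4.2]{BG},
\begin{equation}\label{eq:rho}
\varrho(p^j)\ll p^{j(n-2)}
\end{equation}
for each fixed $j$. By \cite[Prop.~3.1]{BG} and the estimate that follows it,
there are $A,\delta_0>0$ such that each residue class modulo $\ell$ contains
\begin{equation}\label{eq:class}
O(\ell^{1-n}H^{n-2}+\ell^AH^{n-2-\delta_0})
\end{equation}
points of $Y(\ZZ)$ with $|\x|\le H$. Finally, consider the identity
\[
N_r(Y,f;H)=\sum_{k\ge1}\mu(k)\,
\#\{\x\in Y(\ZZ):|\x|\le H,\ f(\x)\ne0,\ k^r\mid f(\x)\}.
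\]
By \cite[Prop.~3.3]{BG}, for every small enough $\Delta>0$ the terms with
$k\le H^\Delta$ contribute
$\mathfrak S(Y,f,r)\mu_\infty(Y;H)+O(H^{n-2-\Delta/2})$. The same proposition
gives the positivity statement.

By the divisor bound, the remaining terms contribute at most $O(H^\ve)$ times the
number of $\x$ with $k^2\mid f(\x)$ for some square-free $k>H^\Delta$. If $k$ has
a prime factor above $H^\Delta$, we apply Proposition \ref{p:tail-quadric}.
Otherwise $k$ has a divisor $k'\in(H^\Delta,H^{2\Delta}]$. By \eqref{eq:rho} and
\eqref{eq:class}, the number of these $\x$ is
\[
\ll\sum_{H^\Delta<k'\le H^{2\Delta}}k'^{2(n-2)+\ve}
\big(k'^{2-2n}H^{n-2}+k'^{2A}H^{n-2-\delta_0}\big)\ll H^{n-2-\Delta/2},
\]
provided that $\Delta$ is small. This proves the theorem.

\subsection{Proof of Theorem \ref{t:SL}}
Put $a=n^2-n$. By Duke, Rudnick and Sarnak \cite{DRS} we have
$\#\Gamma_H\sim c_nH^a$ with $c_n>0$. By \cite[Thm.~3.2]{NS} (see also
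\cite{GN}), there are $A,\delta_0>0$ such that
\begin{equation}\label{eq:NS}
\#\{\gamma\in\Gamma_H:\gamma\equiv\xi\pmod\ell\}
=\frac{\#\Gamma_H}{\#\SL_n(\ZZ/\ell\ZZ)}+O(\ell^AH^{a-\delta_0}),
\end{equation}
uniformly in $\ell$ and $\xi\in\SL_n(\ZZ/\ell\ZZ)$.

We shall see in Lemma \ref{l:reduced} that the subscheme $f=0$ of $\SL_n$ is
reduced. For large $p$ it therefore has $O(p^{n^2-2})$ smooth points and
$O(p^{n^2-3})$ singular points modulo $p$. These have $p^{n^2-2}$ and at most
$p^{n^2-1}$ lifts modulo $p^2$, respectively. Hence
\[
\frac{\varrho(p^r)}{\#\SL_n(\ZZ/p^r\ZZ)}
\le\frac{\varrho(p^2)}{\#\SL_n(\ZZ/p^2\ZZ)}\ll\frac1{p^2}.
\]
The product in the theorem converges absolutely, and it vanishes only if there is
an $r$-power divisor.

Fix $z$. By \eqref{eq:NS}, the proportion of $\gamma\in\Gamma_H$ with
$p^r\nmid f(\gamma)$ for all $p\le z$ tends to the product over $p\le z$. If
$\eta>0$ is small, then \eqref{eq:NS} also shows that the primes $z<p\le H^\eta$
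remove a proportion $O(1/z)+o(1)$. The larger primes remove a proportion $o(1)$,
by Proposition \ref{p:tail-SL}. We conclude by letting $z\to\infty$.

\begin{proof}[Proof of Corollary \ref{c:perm}]
Apply \eqref{eq:class} or \eqref{eq:NS} with $\ell$ a large fixed prime. We find
that a proper subvariety of $Y$ contains a proportion $O(1/\ell)+o(1)$ of the
integral points. Hence every set of positive density is Zariski dense.
\end{proof}

\section{Large moduli on quadrics}\label{s:quadrics}

Throughout this section we adopt the hypotheses of Theorem \ref{t:quadric}. The
first of the next two lemmas contains Theorem \ref{t:values} for quadrics.

\begin{lemma}\label{l:sparse}
There is $\delta>0$ such that, uniformly over sets $\cS$ of at most $H^{d-1/5}$
integers,
\[
\#\{\x\in Y(\ZZ):|\x|\le H,\ f(\x)\in\cS\}\ll H^{n-2-\delta}.
\]
\end{lemma}

\begin{lemma}\label{l:middle}
For every prime $p\le H^{1/4}$ we have
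\[
\#\{\x\in Y(\ZZ):|\x|\le H,\ p^2\mid f(\x)\}\ll p^{-2}H^{n-2+\ve}.
\]
\end{lemma}

Proposition \ref{p:tail-quadric} follows at once. Only $O(H^{d-1/4})$ integers of
size $O(H^d)$ are divisible by the square of a prime $p>H^{1/4}$, and Lemma
\ref{l:sparse} applies to them. By Lemma \ref{l:middle}, the primes
$H^\eta<p\le H^{1/4}$ contribute $O(H^{n-2-\eta+\ve})$.

\subsection{Proof of Lemma \ref{l:sparse}}
Let $M=\lceil4\log_2d\rceil$. Given $\w_1,\w_2\in\ZZ^n$, write
\[
f(\y+u_1\w_1+u_2\w_2)=\sum_{i+j\le d}u_1^iu_2^jf_{i,j}(\y).
\]
Let $\F$ be the system consisting of the forms $f_{i,j}$ with $i+j\le d-1$,
together with $Q(\y)$, $\w_1\cdot\nabla Q(\y)$ and $\w_2\cdot\nabla Q(\y)$.

We claim that $\F$ is $M$-regular for generic $\w_1,\w_2$. The vectors in
\eqref{eq:regular} are the coefficient vectors of $\nabla f(\mathbf X)$ and
$\nabla Q(\mathbf X)$, where
\[
\mathbf X=u_1\w_1+u_2\w_2+\sum_{l=1}^Mt_l(\bv_l+s\bv_l').
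\]
Let $\cP_1$ be the span of $u_1$, $u_2$, the $t_l$ and the $st_l$. Let $\cP$ be
the span of the products of $d-1$ elements of $\cP_1$, so that
$\dim\cP\le d^{M+2}$. A linear relation among our vectors has the shape
\begin{equation}\label{eq:relation}
\lambda(\nabla f(\mathbf X))+\lambda_1(\nabla Q(\mathbf X))=0,
\end{equation}
for functionals $\lambda$ on $\cP$ and $\lambda_1$ on $\cP_1$ that are not both
zero.

For fixed $\lambda,\lambda_1$, the solutions $(\w_i,\bv_l,\bv_l')$ of
\eqref{eq:relation} form a set of codimension at least $n$. If $\lambda=0$ this
holds because $Q$ is non-singular. If $\lambda\ne0$, the codimension is at least
that of the zero set of the terms of top degree. As $d\ge3$, these terms are
$\lambda(\nabla f(\mathbf X))$, and Lemma \ref{l:generic} applies with
$\Psi=\nabla f$ and $\rho=n$. The pairs $(\lambda,\lambda_1)$ form a space of
dimension at most $d^{M+2}+2M+2\le n$, and only their projective class matters.
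This proves the claim.

The pairs that span a plane on which $Q$ is definite form a non-empty open cone
in $\RR^{2n}$. We may therefore fix integer vectors $\w_1,\w_2$ with this
property for which $\F$ is $M$-regular. On completing the square, we see that for
any integer vector $\y$ with $|\y|\ll H$ the equation
\begin{equation}\label{eq:conic}
Q(\y+u_1\w_1+u_2\w_2)=m
\end{equation}
has $O(H^\ve)$ solutions $(u_1,u_2)\in\ZZ^2$.

Let $E$ be the set counted in the lemma and put
\[
\cA=\{\x-u_1\w_1-u_2\w_2:\x\in E,\ u_1,u_2\in\ZZ\cap[1,H]\}.
\]
Then $\#\cA\gg H^{2-\ve}\#E$. Let $D$ be the sum of the degrees of the forms in
$\F$. On $\cA$, the forms other than $f_{0,0}=f$ jointly take $O(H^{D-d})$
values. These values determine the equation \eqref{eq:conic}. For each of its
solutions they also determine $f(\y+u_1\w_1+u_2\w_2)-f(\y)$. Hence
\[
\#\F(\cA)\ll H^{D-d+\ve}\#\cS\le H^{D-1/5+\ve}.
\]
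On the other hand,
\[
D-D_M=2^{-M}\Big(2+\sum_{e=1}^d(d-e+1)e(e-1)\Big)
=2^{-M}\Big(2+2\binom{d+2}4\Big)\le\frac16,
\]
since $2^M\ge d^4$. Theorem \ref{t:main} now forces $\#\cA\ll H^{n-\theta}$ for
some $\theta>0$. Thus $\#E\ll H^{n-2-\theta+\ve}$, as required.

\subsection{Proof of Lemma \ref{l:middle}}
Choose an integer $c\ne0$ and an integer matrix $S$ with $\det S\neq0$ such that
$cQ(\x)=\sum_ja_j(S\x)_j^2$, with integers $a_j$. We may assume that
$p\nmid2ca_1\cdots a_n\det S$. Put $q=p^2$ and $Z=H/q$, so that $Z\ge q$. By
\eqref{eq:rho}, the vectors $S\x$ under consideration lie in $O(q^{n-2})$ classes
$\xi$ modulo $q$. The number in one class is at most
\[
I(\xi)=\int_0^1\prod_{j=1}^n|S_j(\alpha)|\,\mathrm d\alpha,\qquad
S_j(\alpha)=\sum_{\substack{|x|\le CH\\x\equiv\xi_j\ (\mathrm{mod}\ q)}}
e^{2\pi i\alpha a_jx^2},
\]
for a suitable constant $C$.

Write $\alpha=(h+\beta)/q^2$ with an integer $0\le h<q^2$ and $0\le\beta<1$. On
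setting $x=\xi_j+qy$, the sum $S_j$ becomes a quadratic Weyl sum of length $O(Z)$
with leading coefficient $a_j\beta$ modulo $1$. Choose coprime $b,v$ with
$1\le v\le Z$ and $|v\beta-b|\le1/Z$. Weyl's inequality, in its usual refined
form \cite[Ch.~2]{vaughan}, gives
\[
|S_j(\alpha)|\ll W(\beta)=Z^{1+\ve}(v+Z^2|v\beta-b|)^{-1/2}.
\]
Summing over $b$ and $v$, we find that
$\int_0^1W(\beta)^s\,\mathrm d\beta\ll Z^{s-2+\ve}$ for each $s\ge4$, after
renaming $\ve$. In particular $I(\xi)\ll Z^{n-2+\ve}$. There are $O(p^{n+1})$
classes with at most one coordinate prime to $p$. They contribute
$O(p^{5-n}H^{n-2+\ve})$, which is satisfactory.

For any other class, suppose that $p\nmid\xi_1\xi_2$. If
$x\equiv x'\equiv\xi_1\pmod q$ and $a_1x^2\equiv a_1x'^2\pmod{q^2}$, then
$x\equiv x'\pmod{q^2}$. There are $O(Z^2/q)$ such pairs, and the same holds for
$\xi_2$. Orthogonality and Cauchy's inequality give
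\[
\frac1{q^2}\sum_{0\le h<q^2}
\Big|S_1\Big(\frac{h+\beta}{q^2}\Big)S_2\Big(\frac{h+\beta}{q^2}\Big)\Big|
\ll\frac{Z^2}q.
\]
We bound the other $n-2$ sums by $W(\beta)$ and obtain
$I(\xi)\ll Z^{n-2+\ve}/q$. Summing over $O(q^{n-2})$ classes completes the proof.

\section{Large moduli on $\SL_n$}\label{s:SL}

We now prove Proposition \ref{p:tail-SL} and the remaining case of Theorem
\ref{t:values}. We keep $a=n^2-n$ and set
\[
M=\lfloor2\log_2d\rfloor+5,\qquad\rho=(d+1)^{2M},\qquad k=3\rho.
\]
Then $2^M>16d^2$ and $n>10\rho$. We write $U(\gamma)\in\Mat_{n,k}$ for the matrix
formed by the first $k$ columns of $\gamma$.

\subsection{The distribution of lattice points}
We use a theorem of Maucourant \cite{maucourant}. As $H\to\infty$, the measures
$H^{-a}\sum_{\gamma\in\Gamma}\delta_{\gamma/H}$ on $\Mat_n(\RR)$ converge vaguely
to a non-zero Radon measure $\nu$, which is also the limit of the rescaled Haar
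measure. It is a multiple of the Leray measure on the hypersurface $\det x=0$.
Thus $\nu$ is carried by the matrices of rank $n-1$, is homogeneous of degree
$a$, and is invariant under multiplication by $\SL_n(\RR)$. In particular, for
each fixed $h\in\SL_n(\RR)$,
\begin{equation}\label{eq:skew}
\#\{\gamma\in\Gamma:\|\gamma h^{-1}\|\le H\}\sim c_nH^a.
\end{equation}

Our first lemma says that $U(\gamma)$ varies freely.

\begin{lemma}\label{l:free}
Let $C>0$, and let $\cA_H\subset\Mat_{n,k}(\ZZ)$ have $o(H^{nk})$ elements. Then
$U(\gamma)\in\cA_H$ for only $o(H^a)$ elements $\gamma\in\Gamma_{CH}$.
\end{lemma}

\begin{proof}
Let $v(x)$ be the volume of the parallelepiped spanned by the first $n-1$ columns
of $x$. A matrix $x$ of rank $n-1$ has $v(x)=0$ only if $\ker x$ lies in a fixed
hyperplane. By rotation invariance, this set has $\nu$-measure zero. Hence the
number of $\gamma\in\Gamma_{CH}$ with $v(\gamma)\le\ve H^{n-1}$ is at most
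$(c(\ve)+o(1))H^a$, where $c(\ve)\to0$ as $\ve\to0$.

For the other $\gamma$ with $U(\gamma)\in\cA_H$, there are $o(H^a)$ choices for
the first $n-1$ columns. The last column lies in a fixed coset of the lattice
that they span. Since $v(\gamma)>\ve H^{n-1}$, the non-zero vectors of this
lattice have length $\gg\ve H$. For fixed $\ve$ there are therefore $O(1)$
choices for the last column.
\end{proof}

In the next lemma it is essential that $c$ does not depend on $h$.

\begin{lemma}\label{l:lopsided}
There is $c>0$, depending only on $n$, with the following property. Suppose that
$E_H\subset\Gamma_H$ and $\#E_H\ge\delta H^a$ for an unbounded set of $H$. Then
for every $h\in\SL_n(\RR)$ there are $g\in\Gamma$ and $\kappa>0$ such that
\[
\#\{\gamma\in\Gamma:\gamma g\in E_H,\ \|\gamma h^{-1}\|\le\kappa H\}
\ge c\delta(\kappa H)^a
\]
for an unbounded set of $H$.
\end{lemma}

\begin{proof}
Along a subsequence, $H^{-a}\sum_{\gamma\in E_H}\delta_{\gamma/H}$ converges to a
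measure $\mu\le\nu$ on the closed unit ball, of mass at least $\delta$. Let
$\sigma$ be the rotation invariant probability measure on $\PP^{n-1}(\RR)$. Under
$x\mapsto\ker x$, the restriction of $\nu$ to the ball maps to a multiple of
$\sigma$. Hence $\mu$ maps to $\varphi\sigma$ for a bounded function $\varphi$
with $\int\varphi\,\mathrm d\sigma\ge\delta$.

Let $a_\tau=\operatorname{diag}(e^\tau,\dots,e^\tau,e^{-(n-1)\tau})$. By Moore's
ergodicity theorem \cite{moore}, for almost every $y\in\SL_n(\RR)$ the trajectory
$a_\tau y\Gamma$ accumulates at every point of $\SL_n(\RR)/\Gamma$ as
$\tau\to\infty$. This property is preserved when $y$ is multiplied on the left by
an element $b$ for which $a_\tau ba_{-\tau}$ converges. These $b$ form a
parabolic subgroup $P$, and $\SL_n(\RR)=P\cdot\SO(n)$. So the property holds for
almost every $\omega\in\SO(n)$. Let $\mathbf e_n$ be the last standard basis
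vector. We may fix such an $\omega$ for which the line
$\xi=\RR\omega^{-1}\mathbf e_n$ is a Lebesgue point of $\varphi$ with
$\varphi(\xi)\ge\delta$.

There are arbitrarily large $\tau$ for which $a_\tau\omega=h'hg$, where
$g\in\Gamma$ and $h'$ has operator norm at most $2$. Fix one so large that
\[
\mu\{x:\angle(\ker x,\xi)<e^{-n\tau}\}\gg_n\delta e^{-n(n-1)\tau}
=\delta e^{-a\tau}.
\]
If $\|x\|\le1$ and $\angle(\ker x,\xi)<e^{-n\tau}$, then the last column of
$x\omega^{-1}$ has length at most $e^{-n\tau}$. Hence
\[
\|xg^{-1}h^{-1}\|=\|x\omega^{-1}a_{-\tau}h'\|\le2\sqrt2e^{-\tau}.
\]
With $\kappa=4e^{-\tau}$, the open set $\{x:\|xg^{-1}h^{-1}\|<\kappa\}$ thus has
$\mu$-measure $\gg_n\delta\kappa^a$. The lemma follows from weak convergence.
\end{proof}

\subsection{Unipotent directions}
For $V\in\Mat_{k,n-k}$ put
\[
u_V=\begin{pmatrix}I_k&V\\0&I_{n-k}\end{pmatrix}.
\]
Then $u_Vu_{V'}=u_{V+V'}$ and $\gamma u_V=\gamma+(0\mid U(\gamma)V)$. In
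particular $U(\gamma u_V)=U(\gamma)$. The part of $f(\gamma u_V)$ of degree $d$
in $V$ is $\Phi(U(\gamma),V)$, where
\[
\Phi(U,V)=f\big((0\mid UV)\big).
\]

\begin{lemma}\label{l:rank}
Let $f$ be any non-singular form of degree $d$ on $\Mat_n(\CC)$. Then the zero
set of $\nabla_U\Phi$ has codimension at least $\rho$, and $\Phi$ is irreducible.
\end{lemma}

\begin{proof}
Let $F(X)=f((0\mid X))$ for $X\in\Mat_{n,n-k}$. The cone $\Sigma=\{\nabla F=0\}$
has dimension at most $nk$, since otherwise the remaining $nk$ partial
derivatives of $f$ would have a common non-trivial zero on it. We have
$\nabla_U\Phi=\nabla F(UV)V^T$.

It suffices to bound the codimension inside the linear subspace on which the last
$\rho$ columns of $U$ vanish. Let $U_1$ consist of the first $2\rho$ columns of
$U$. Let $V_1$ and $V_2$ consist of the first $2\rho$ and the last $\rho$ rows of
$V$. On our subspace $UV=U_1V_1$. If $U_1V_1\notin\Sigma$, the equation
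$\nabla F(U_1V_1)V_2^T=0$ imposes at least $\rho$ independent linear conditions
on $V_2$.

It remains to consider the pairs with $U_1V_1\in\Sigma$. Those for which $U_1$ or
$V_1$ has rank less than $2\rho$ form a set of codimension at least
$n-5\rho+1\ge\rho$. On the other pairs, multiplication is a map with
equidimensional fibres onto the matrices of rank $2\rho$ in $\Mat_{n,n-k}$. These
matrices form a variety of dimension $2\rho(2n-5\rho)$. The preimage of $\Sigma$
therefore has codimension at least
\[
2\rho(2n-5\rho)-3\rho n=\rho(n-10\rho)\ge\rho.
\]
Finally, if $\Phi=\Phi_1\Phi_2$ with non-constant factors, then $\nabla_U\Phi$
vanishes on the cone $\Phi_1=\Phi_2=0$. This has codimension at most $2$, which
is impossible.
\end{proof}

\begin{lemma}\label{l:directions}
Let $f$ be any non-singular form of degree $d$ on $\Mat_n$ with integer
coefficients. There are $V_0,\dots,V_M\in\Mat_{k,n-k}(\ZZ)$, with entries
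$O_{n,d}(1)$, having the following properties.
\begin{enumerate}
\item[(i)] The coefficients of $\Phi(U,t_0V_0+\dots+t_MV_M)$ form an $M$-regular
system of forms in $U$.
\item[(ii)] The forms $\Phi(U,V_0)$ and $\Phi(U,V_1)$ are coprime.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:generic} to $\Psi=\nabla_U\Phi$, which has bidegree $(d-1,d)$.
Take $\cP_1$ to be spanned by the monomials $t_l$ and $st_l$ of
\eqref{eq:regular}, and $\cP_2$ to be spanned by $M+1$ further variables. Then
$\dim\cP\le d^M(d+1)^M\le\rho$. Hence some maximal minor of the matrix of vectors
in \eqref{eq:regular} is a non-zero polynomial in the $V_l$, $\bv_l$ and
$\bv_l'$.

Take any $V_0$ with $\Phi(\cdot,V_0)\ne0$. No irreducible factor of this form
divides $\Phi$, since $\Phi$ is irreducible and involves $V$. So (ii) holds for
generic $V_1$. Thus the resultant of the two binary forms
$\Phi(s_1U'+s_2U'',V_i)$, for $i=0,1$, is a non-zero polynomial in
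$V_0,V_1,U',U''$.

The product of the minor and the resultant has degree $O_{n,d}(1)$. It is
therefore non-zero at an integer point with coordinates $O_{n,d}(1)$, and both
properties hold there.
\end{proof}

We can now supply the fact that was used in \S\ref{s:small}.

\begin{lemma}\label{l:reduced}
The subscheme $f=0$ of $\SL_n$ is reduced over $\CC$.
\end{lemma}

\begin{proof}
The ring $\CC[\SL_n]$ is a unique factorisation domain. Suppose that
$\psi^2\mid f$ in this ring, and let $g\in\SL_n(\CC)$. Apply Lemma \ref{l:rank}
to the form $x\mapsto f(xg)$. For generic $\gamma$, it shows that the polynomial
$V\mapsto f(\gamma u_Vg)$ has degree $d$ and a square-free leading form. Hence
$\psi(\gamma u_Vg)$ does not depend on $V$. So $\psi$ is invariant under right
translation by all the matrices $g^{-1}u_Vg$. These generate $\SL_n(\CC)$, and
$\psi$ is constant.
\end{proof}

\subsection{Proof of Proposition \ref{p:tail-SL} and Theorem \ref{t:values}}
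We may assume that $\eta<1$. Let $E_H$ be the set of $\gamma\in\Gamma_H$ such
that
\begin{enumerate}
\item[(a)] $f(\gamma)\in\cS_H$, in the case of Theorem \ref{t:values}; or
\item[(b)] $p^2\mid f(\gamma)$ for some $p>H^\eta$, in the case of Proposition
\ref{p:tail-SL}.
\end{enumerate}
Suppose for a contradiction that $\#E_H\ge\delta H^a$ for some $\delta>0$ and an
unbounded sequence of $H$. We pass to subsequences freely and take $H$ to be
large.

\subsubsection*{Finding a grid}
Let $K=d+1$ in case (a) and $K=d\lceil d/\eta\rceil$ in case (b). With $c$ as in
Lemma \ref{l:lopsided}, put
\[
\delta_1=\frac{c\delta}{3\cdot2^{a+1}c_n},\qquad
L=\big\lceil(M+1)K^2\delta_1^{-K^{M+1}}\big\rceil.
\]
Choose $\lambda\ge1$ so large that $\|\sum_lt_lV_l\|\le\lambda^n$ whenever the
$t_l$ lie in $[L]$ and the $V_l$ obey the bound of Lemma \ref{l:directions}.
Apply Lemma \ref{l:lopsided} with
\[
h=\operatorname{diag}(\lambda^{k-n}I_k,\lambda^kI_{n-k}).
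\]
We obtain $g$, $\kappa$ and a set $E_H'$ of at least $c\delta(\kappa H)^a$
matrices $\gamma$ with $\gamma g\in E_H$ and $\|\gamma h^{-1}\|\le\kappa H$.
Replace $f$ by the non-singular form $x\mapsto f(xg)$, so that (a) or (b) holds
on $E_H'$. Fix $V_0,\dots,V_M$ for this form as in Lemma \ref{l:directions}. From
now on, implied constants may depend on everything except $H$.

In case (b), choose a prime $p(\gamma)>H^\eta$ with $p(\gamma)^2\mid f(\gamma)$
for each $\gamma\in E_H'$. By Ekedahl's sieve (see \cite{ekedahl} and
\cite[Lemma~5.1]{poonen}), two coprime polynomials in $N$ variables have a common
prime factor above $H^\eta$ at only $o(H^N)$ integer points of size $O(H)$.
Together with Lemma \ref{l:free}, this shows that $p(\gamma)$ divides both
$\Phi(U(\gamma),V_0)$ and $\Phi(U(\gamma),V_1)$ for only $o(H^a)$ of the
$\gamma$. After possibly exchanging $V_0$ and $V_1$, we may retain at least a
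third of $E_H'$ and assume that
\begin{equation}\label{eq:coprime}
p(\gamma)\nmid\Phi(U(\gamma),V_0)\qquad(\gamma\in E_H').
\end{equation}

In both cases, let $\mathscr R=\{\gamma\in\Gamma:\|\gamma h^{-1}\|\le2\kappa H\}$.
By \eqref{eq:skew} we have $\#E_H'\ge\delta_1\#\mathscr R$. For $t_0\in[L]$ and
$\bt\in[L]^M$, write $u(t_0,\bt)=u_V$ with $V=\sum_{l=0}^Mt_lV_l$. The matrix
$hu_V^{-1}h^{-1}=u_{-V/\lambda^n}$ has operator norm at most $2$, and so
$E_H'u(t_0,\bt)^{-1}\subset\mathscr R$. Hence, if $\gamma$ is uniform on
$\mathscr R$, each of the events $\gamma u(t_0,\bt)\in E_H'$ has probability at
least $\delta_1$.

Lemma \ref{l:grid} now provides sets $T_0,\dots,T_M\subset[L]$ of $K$ elements,
and a set $\mathscr Z\subset\mathscr R$ with $\#\mathscr Z\gg H^a$, such that
\begin{equation}\label{eq:grid}
\gamma u(t_0,\bt)\in E_H'\qquad
(\gamma\in\mathscr Z,\ t_0\in T_0,\ \bt\in T_1\times\dots\times T_M).
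\end{equation}
We shrink $T_1,\dots,T_M$ to $d+1$ elements each.

\subsubsection*{The lower bound}
Let $\gamma$ be uniform on $\mathscr Z$ and write
\[
f(\gamma u(t_0,\bt))=\sum_{j=0}^dP_j(\bt)t_0^{d-j},\qquad\deg P_j\le j.
\]
The top coefficients of $P_0,\dots,P_d$ are the forms of Lemma
\ref{l:directions}(i), evaluated at $U(\gamma)$. By Lemma \ref{l:free}, Corollary
\ref{c:entropy} applies to $U(\gamma)$ and to every subsystem of these forms. The
hypothesis of Lemma \ref{l:entropy} therefore holds with $\Lambda=0$ and with all
weights equal to $d(1-d2^{-M})\log H$. Since $2^M>16d^2$, we have
\[
d(1-d2^{-M})\sum_{j=0}^d(1-j2^{-M})
\ge d(d+1)\Big(1-\frac{3d}{2^{M+1}}\Big)\ge d(d+1)-\frac{d+1}{10}.
\]
So there is $\bt\in T_1\times\dots\times T_M$ such that, as $\gamma$ runs over
$\mathscr Z$, we obtain at least
\begin{equation}\label{eq:lower}
H^{d(d+1)-(d+1)/10}
\end{equation}
distinct polynomials $q(s)=f(\gamma u(s,\bt))=q_0s^d+\dots+q_d$. Their
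coefficients are integers of size $O(H^d)$.

\subsubsection*{The upper bound}
In case (a), $q$ is determined by its values on $T_0$, which lie in $\cS_H$ by
\eqref{eq:grid}. This leaves at most $H^{d(d+1)-(d+1)/5}$ possibilities, contrary
to \eqref{eq:lower}.

In case (b) we have $q_0=\Phi(U(\gamma),V_0)$. By \eqref{eq:coprime} and
\eqref{eq:grid}, for each $s\in T_0$ there is a prime $p_s>H^\eta$ with
$p_s^2\mid q(s)$ and $p_s\nmid q_0$. We fix $q_0,\dots,q_{d-1}$, in $O(H^{d^2})$
ways, and count the choices for $q_d$.

If $p_s>H^{d/4}$ for some $s$, there are $O(H^{3d/4})$ choices for $q(s)$, and
hence for $q_d$. Suppose instead that all the $p_s$ are at most $H^{d/4}$. A
prime $p>L$ that does not divide $q_0$ can divide $q(s)$ for at most $d$ elements
$s\in T_0$. So at least $d/\eta$ of the primes $p_s$ are distinct. We may
therefore select distinct primes among them with product
$\Pi\in(H^{d/4},H^{d/2}]$. Given $\Pi$, there are $O(1)$ ways to match its prime
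factors with elements of $T_0$. Each matching confines $q_d$ to one residue class
modulo $\Pi^2\le H^d$. The number of choices for $q_d$ is thus
\[
\ll\sum_{\Pi>H^{d/4}}\frac{H^d}{\Pi^2}\ll H^{3d/4}.
\]
Altogether there are $O(H^{d(d+1)-d/4})$ possibilities for $q$. As
$d/4>(d+1)/10$, this contradicts \eqref{eq:lower} and completes the proof.

\end{document}
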